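\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vt}{\vartheta}
\newcommand{\lec}{\lesssim}
\newcommand{\tmu}{\tilde\mu}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\err}{\mathrm{err}}

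\begin{document}
\title[Drift of degree two harmonic maps]{Sharp drift rates, concentration, and winding in degree two Landau--Lifshitz and Schr\"odinger maps on $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $2$-equivariant solutions of the Landau--Lifshitz equation with energy near the minimum, for all values of the coefficients and with no further symmetry. They are global and converge uniformly to the family of harmonic maps. The logarithm of the scale is $o(\sqrt{\log t})$ in the presence of dissipation and $o(\log t/\log\log t)$ for Schr\"odinger maps, and both rates are optimal. In the dissipative case we determine all possible asymptotic motions of the scale and the angle, and derive an equation for them in terms of the initial data. Each of these motions also occurs for Schr\"odinger maps, which can therefore concentrate in infinite time or wind forever. The proofs use a normal form obtained by parallel transport in the scale variable.
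\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Results}

The Landau--Lifshitz equation for maps $\vec u(t,\cdot):\R^2\to\mathbb S^2\subset\R^3$ is
\begin{equation}\label{LL}
\vec u_t=a_1(\Delta\vec u+|\nabla\vec u|^2\vec u)+a_2\,\vec u\times\Delta\vec u,\qquad a=a_1+ia_2\ne0,\quad a_1\ge0 .
\end{equation}
Its extreme cases are the harmonic map heat flow ($a_2=0$) and the Schr\"odinger map equation ($a_1=0$). The energy $\E(\vec u)=\frac12\int|\nabla\vec u|^2dx$ is nonincreasing, and is conserved if $a_1=0$.

Put $\vec k=(0,0,1)$ and $R=\vec k\times$. Let $\Sigma_m$ be the class of finite energy maps $\vec u=e^{m\theta R}\vec v(r)$ with $\vec v(0)=-\vec k$ and $\vec v(\infty)=\vec k$. The minimum of $\E$ on $\Sigma_m$ is $4\pi m$. It is attained at the harmonic maps $e^{m\theta R}\vec h[\mu]$, where
\[
\vec h[\mu]=e^{\al R}(h_1,0,h_3)(r/s),\quad \mu=m\log s+i\al,\quad h_1=\frac{2r^m}{r^{2m}+1},\quad h_3=\frac{r^{2m}-1}{r^{2m}+1}.
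\]
A solution of nearly minimal energy stays close to this family. The problem is to describe the motion of the scale $s$ and the angle $\al$.

For $m\ge3$, Gustafson, Nakanishi and Tsai \cite{GNT} proved that $\mu(t)$ converges, for every $a$; the case $m\ge4$ of Schr\"odinger maps goes back to \cite{GKT}. For $m=1$, finite time blow-up occurs \cite{CDY,MRR,Pe}. In the borderline case $m=2$, the paper \cite{GNT} treats the heat flow under the constraint $v_2\equiv0$, which freezes $\al$. It gives a formula for $s(t)$, and shows that $s(t)$ may tend to $0$ or $\infty$, or oscillate. Jeong and Kim \cite{JK} have sharpened that formula and extended it to arbitrary energy, still for the heat flow with $v_2\equiv0$.

For Schr\"odinger maps with $m=2$ and $\E\le8\pi+\de^2$, Bejenaru, Pillai and Tataru \cite{BPT} proved global existence, global dispersive bounds, and, when $s(0)=1$,
\begin{equation}\label{BPTbound}
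\exp\big(-\langle t\rangle^{C\de^2}\big)\lec s(t)\lec\langle t\rangle^{1/2}.
\end{equation}
They also showed that $\mu$ is bounded for perturbations in $\dot B^1_{2,1}$. They left open whether blow-up or relaxation in infinite time can occur, and announced future work on that question; we are not aware that it has appeared. Infinite time concentration is known in the different regime of bubble towers with $m\ge3$ \cite{Yin}.

From now on $m=2$, and $\Sigma(\de)=\{\vec u\in\Sigma_2\mid\E(\vec u)<8\pi+\de^2\}$. Our first result covers every $a$, with no constraint on $v_2$.

\begin{thm}\label{thm1}
For each $a$ as in \eqref{LL} there are $\de_0,C>0$ with the following property. If $0<\de\le\de_0$ and $\vec u(0)\in\Sigma(\de)$, then the solution is global, and there is a continuous $\mu=2\log s+i\al:[0,\infty)\to\C$ such that
\begin{equation}\label{conv}
\|\vec u(t)-e^{2\theta R}\vec h[\mu(t)]\|_{L^\infty}+a_1\E\big(\vec u(t)-e^{2\theta R}\vec h[\mu(t)]\big)\to0\quad(t\to\infty).
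\end{equation}
With $t_*=e^e+t/s(0)^2$, we have for all $t\ge0$
\begin{equation}\label{unif}
|\mu(t)-\mu(0)|\le C\Big(\log\log t_*+\de^2\frac{\log t_*}{\log\log t_*}\Big).
\end{equation}
Moreover, as $t\to\infty$,
\begin{equation}\label{rates}
|\mu(t)|=\begin{cases}o(\sqrt{\log t})&(a_1>0),\\ o(\log t/\log\log t)&(a_1=0).\end{cases}
\end{equation}
\end{thm}

Thus \eqref{BPTbound} improves to $s(t)=t^{o(1)}$. The particular function $\mu$ that we use is fixed in Section \ref{sec:frame}. The next theorem relates it to the initial value $\omega_0$ of $\omega=v_1+iv_2$. Finite energy implies $\omega_0(e^y)\in H^1(\R_y)$. For Schr\"odinger maps we impose the scale invariant condition
\begin{equation}\label{tail}
|\p_r^2\vec v(0,r)|=O(r^{-2})\qquad(r\to\infty).
\end{equation}

\begin{thm}\label{thm2}
Let $0<\de\le\de_0$.
\begin{enumerate}
\item Let $\vec u(0)\in\Sigma(\de)$, and assume \eqref{tail} if $a_1=0$. Then $\mu(t)=\zeta(\log\sqrt t)+o(1)$ for a locally absolutely continuous $\zeta:[0,\infty)\to\C$ satisfying
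\begin{equation}\label{ode}
\zeta'(y)-\frac4\pi e^{-i\Im\zeta(y)}\omega_0(e^y)\in L^1(0,\infty).
\end{equation}
\item Let $a$ be arbitrary, and let $\zeta_*:[0,\infty)\to\C$ be any function with $\zeta_*'\in L^2(0,\infty)$. Then there is $\vec u(0)\in\Sigma(\de)$, satisfying \eqref{tail}, such that $\mu(t)=\zeta_*(\log\sqrt t)+o(1)$.
\end{enumerate}
\end{thm}

For $a_1>0$ this is a complete classification: up to $o(1)$, the possible functions $\mu(e^{2y})$ are exactly those with derivative in $L^2$. When $\zeta$ is real, \eqref{ode} is the formula $\log s(t)=\frac2\pi\int_1^{\sqrt t}v_1(0,r)\frac{dr}r+\text{const}+o(1)$ of \cite{GNT,JK}.

The choices $\zeta_*=\mp(1+y)^{1/3}$ give solutions with $s(t)\to0$ and $s(t)\to\infty$. For $a_1=0$ this answers the question from \cite{BPT}. The choice $\zeta_*=i(1+y)^{1/3}$ gives a bubble of convergent size that winds infinitely often. The choice $\zeta_*'=\sum_n2^{-n}y_n^{-1/2}1_{[0,y_n]}$, with $y_n\to\infty$ fast, shows that the first line of \eqref{rates} cannot be improved.

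Without \eqref{tail}, Schr\"odinger maps can move much faster, and the second line of \eqref{rates} is optimal as well.

\begin{thm}\label{thm3}
Let $a_1=0$. There is $c>0$ such that the following hold for $0<\de\le\de_0$.
\begin{enumerate}
\item For either sign and every sufficiently large $T$, there is $\vec u(0)\in\Sigma(\de)$ with $s(0)=1$ and $\pm\log s(T)\ge c\de^2\log T/\log\log T$.
\item Let $\varpi(t)>0$ tend to $0$ as $t\to\infty$. Then, for a dense $G_\de$ set of data in $\Sigma(\de)$ and for both signs,
\[
\limsup_{t\to\infty}\frac{\pm\log s(t)}{\varpi(t)\log t/\log\log t}=+\infty .
\]
\end{enumerate}
\end{thm}

In particular a generic Schr\"odinger map in $\Sigma(\de)$ has $\liminf s=0$ and $\limsup s=\infty$, and \eqref{tail} cannot be dropped from Theorem \ref{thm2}(1). Note that Theorem \ref{thm3} concerns the scale only. We do not determine the best constants, and we do not treat energies far above $8\pi$.

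\subsection{The main difficulty and the main idea}
The following is only a guide to the proofs. To leading order the parameters obey
\begin{equation}\label{model}
\dot\mu=e^{-i\al}\dot w,
\end{equation}
where $w(t)\in\C$ is a linear functional of the radiation. The energy controls $w$ in $\dot H^{1/2}_t$, which just fails to give a bound in $L^\infty_t$. The normal form of \cite{GNT} integrates \eqref{model} by parts. This produces the term $\dot\al\,w$, which is the obstruction identified there.

We remove the radiation one scale at a time instead, and update the angle as we go. Since \eqref{model} is a linear system for $e^{\mu/2}$ with coefficients in $\mathfrak{su}(1,1)$, this amounts to parallel transport in the variable $\log r$. The curvature of the connection is integrable in space-time, and Lemma \ref{lem:nf} is the corresponding holonomy estimate.

Suppose that $\La\sim\log t$ dyadic scales are active. On a time interval where the radiation has size $\ep$, the transport has length $L\lec\ep\sqrt\La$, and it amplifies the curvature $\ep^2$ by $e^L$. We can afford $L\sim\log\La$. This needs $\de^2\La/L^2$ intervals, and gives the bound $\de^2\La/\log\La$.

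The same count suggests the extremal solutions. A wave that focuses at the origin and disperses again drives $w$ around a thin loop of length $L$. When $e^{-L}$ is much smaller than the width of the loop, the return trip repeats the displacement of the outward trip instead of undoing it. We send in $\de^2\La/L^2$ such waves, one after another.

\subsection{Organization of the paper}
Section \ref{sec:frame} recalls the coordinates of \cite{GNT}, and Section \ref{sec:decay} gives the decay of the remainder. Section \ref{sec:par} writes the parameter equation as a conservation law. The normal form and the proof of Theorem \ref{thm1} are in Section \ref{sec:nf}, except for the first line of \eqref{rates}, which is proved with Theorem \ref{thm2} in Section \ref{sec:asy}. Theorem \ref{thm3} is proved in Section \ref{sec:sharp}. The linear estimates are proved in Section \ref{sec:lin}.

\subsection{Some further notation}
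Spatial $L^p$ norms and $(f|g)=\int f\bar g\,r\,dr$ use the measure $r\,dr$ unless another is shown. We write $\|f\|=\|f\|_{L^2}$, $\|f\|_X=\|f_r\|+\|f/r\|$, $f^s=f(r/s)$, and
\[
\Delta_1=\p_r^2+r^{-1}\p_r-r^{-2},\qquad U(t)=e^{it\Delta_1},\qquad\Gamma F(t)=\int_0^tU(t-t')F(t')\,dt'.
\]
The dot product on $\C^3$ is bilinear, and $\xi\circ\be=\Re\xi\Re\be+\Im\xi\Im\be$ for $\xi\in\C$, $\be\in\C^3$. The letters $c,\sigma$ denote small positive constants. If $a_1=0$ we take $a=i$. This is no loss, by a linear change of time and the reflection $v_2\mapsto-v_2$.

\section{Generalized Hasimoto transform and decomposition}\label{sec:frame}

We use the transform of \cite{CSU} in the form of \cite[Sections 2--4]{GNT}. Let $\be$ be the frame with $\Re\be\perp\vec v$, $|\Re\be|=1$, $\Im\be=\vec v\times\Re\be$, and
\[
\be_r=-(\be\cdot\vec v_r)\vec v,\qquad\be|_{r=\infty}=\bi:=(1,i,0).
\]
Define the real function $S$ by $\be_t=iS\be-(\be\cdot\vec v_t)\vec v$, and put
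\[
\nu=\vec k\cdot\be,\qquad q=\vec v_r\cdot\be-\frac{2\nu}r,\qquad L=\p_r+\frac{2v_3}r,\qquad L^*=-\p_r-\frac{1-2v_3}r .
\]
Then $|\nu|=|\omega|$, $\E=8\pi+\pi\|q\|^2$, $\nu_r=-v_3(q+2\nu/r)$, and \eqref{LL} gives
\begin{equation}\label{qeq}
\vec v_t\cdot\be=-aL^*q,\qquad q_t-iSq=-aLL^*q .
\end{equation}
For $a=i$ the second equation reads $q_t=i(\Delta_1-V)q$, with
\begin{equation}\label{V}
\begin{gathered}
V=\frac{4(1-v_3)}{r^2}+\frac2r\Re(\bar\nu q)-S,\qquad S=\Theta-2\int_r^\infty\Theta\,\frac{dr'}{r'},\\
\Theta=\frac12|q|^2+\frac2r\Re(\bar\nu q).
\end{gathered}
\end{equation}

Along $\vec h[\mu]$ we use the frame $\bff=e^{\al R}(h_3^s,i,-h_1^s)$. It satisfies
\begin{equation}\label{f}
\bff_r=\frac{2h_1^s}r\vec h[\mu],\qquad\bff_t=-ih_3^s\dot\al\,\bff-h_1^s\dot\mu\,\vec h[\mu].
\end{equation}
Fix a real $\varphi\in C_c^\infty((\frac12,1))$ with $(h_1|\varphi)=1$, and decompose
\begin{equation}\label{dec}
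\vec v=z\circ\bff+(1+\gamma)\vec h[\mu],\qquad\gamma=\sqrt{1-|z|^2}-1,\qquad(z|\varphi^s)=0 .
\end{equation}
We take the following two facts from the literature, for small $\de$.

\smallskip
\emph{Coordinates} \cite[Lemma 4.1]{GNT}. Each map in $\Sigma(\de)$ has a unique decomposition \eqref{dec} with $\|z\|_{L^\infty}\lec\de$. It satisfies $\|z\|_{L^\infty}+\|z\|_X+\|\vec v-\vec h[\mu]\|_X\lec\|q\|$. The map $\vec u\mapsto(\mu,q)$ is a homeomorphism onto $(\C/2\pi i\Z)\times\{\pi\|q\|^2<\de^2\}$. The functions $z\in X$ and $\be\in L^\infty$ depend continuously on $\vec u$.

\smallskip
\emph{Local theory} (\cite[Theorem 1.4]{GKT}, \cite[Section 8]{GNT}). Data in $\Sigma(\de)$ give a unique maximal solution, continuous in $t$ with values in $\Sigma(\de)$ and depending continuously on the data. It continues as long as $\mu$ is bounded. On compact time intervals $q\in L^2_tL^\infty$ and $q/r\in L^2_tL^2$, and $q\in L^2_tX$ if $a_1>0$. For $a=i$, $\dot H^2$ regularity persists.

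\smallskip
We always lift $\al(t)$ continuously to $\R$. The decay of the remainder is measured by
\[
Y(t,\rho)^2=\int_0^\rho|q(t,r)|^2\frac{dr}r,\qquad Y(t)=Y(t,\infty),\qquad\ep(I)=\|Y\|_{L^2(I)} .
\]
From \eqref{dec} we have
\[
|\omega|\lec h_1^s+|z|,\qquad|v_3-h_3^s|\lec h_1^s|z|+|z|^2,\qquad|\vec v_r|\lec|q|+|\omega|/r .
\]

\begin{lem}
We have
\begin{equation}\label{zpt}
|z(r)|\lec\int_0^{\max(r,s)}\min\Big(\frac r{r'},\frac{r'}r\Big)^{3/2}|q(r')|\,dr'.
\end{equation}
Hence $\|z/r\|_{L^4}\lec\|q\|_{L^4}$, and for $\rho\ge s$,
\begin{equation}\label{zY}
\|z/r\|_{L^\infty(0,\rho)}+\|z/r\|_{L^2((0,\rho),dr/r)}\lec Y(t,\rho).
\end{equation}
\end{lem}

\begin{proof}
Let $L^s=\p_r+2h_3^s/r=h_1^s\p_r(h_1^s)^{-1}$. By \eqref{f},
\[
L^sz=(q\circ\be)\cdot\bff-\frac2r(v_3-h_3^s)z+\frac2rh_1^s\gamma=O(|q|+\de|z|/r).
\]
The orthogonality condition gives
\[
z(r)=s^{-2}\int\Big(\int_{r''}^r\frac{h_1^s(r)}{h_1^s(r')}L^sz(r')\,dr'\Big)(h_1\varphi)^s(r'')\,r''dr''.
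\]
On the domain of integration, $r'\le\max(r,s)$ and $h_1^s(r)/h_1^s(r')\lec\min(r/r',r'/r)^2$. We iterate the resulting inequality for the bounded function $|z|$. Since $e^{-2|x|}*e^{-3|x|/2}\lec e^{-3|x|/2}$ and $\de$ is small, this yields \eqref{zpt}. The other bounds follow by Young's inequality in $\log r$.
\end{proof}

\section{Decay estimates for the remainder}\label{sec:decay}

We show that on the whole interval of existence $I_{\max}$,
\begin{equation}\label{kato}
\ep(I_{\max})\lec\de .
\end{equation}
We also prove refinements of this bound that are needed for Theorem \ref{thm2}.

\subsection{Dissipative case}
Let $a_1>0$. We have $\|L^{s*}f\|^2=\|f_r\|^2+\int(5-4h_3^s)|f|^2dr/r$ and $L^*-L^{s*}=O(\de/r)$, so $\|L^*f\|\sim\|f\|_X$. For a bounded Lipschitz weight $w$, \eqref{qeq} gives
\begin{equation}\label{wt}
\p_t\|wq\|^2=-2\Re\big[a\,(L^*q|L^*(w^2q))\big].
\end{equation}
Taking $w=1$ we get $\|q\|_{L^2_tX}\lec\de$, hence \eqref{kato}.

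Next take $w=\min(r^{-\sigma},n)$. The right side of \eqref{wt} is at most $-2a_1\|L^*(wq)\|^2+C\sigma\|wq\|_X^2$, which is nonpositive for small $\sigma$. By \eqref{kato}, some $t'\in(0,t)$ has $Y(t')\lec\de/\sqrt t$. Interpolating at time $t'$, letting $n\to\infty$, and using \eqref{zpt}, we obtain
\begin{equation}\label{disslocal}
\|r^{-\sigma}q(t)\|\lec\de t^{-\sigma/2},\qquad|z(t,r)|\lec\de(r/\sqrt t)^\sigma .
\end{equation}
Finally let $w$ be a smooth cutoff to $r>\rho$. Then \eqref{wt} shows that $\sup_t\|q(t)\|_{L^2(r>\rho)}\to0$ as $\rho\to\infty$. Together with \eqref{disslocal}, this proves $\|q(t)\|\to0$ for global solutions.

\subsection{Dispersive case}
Let $a=i$. Put $W_2=rL^2$, $W_4=L^4$, $W_6=L^3$, and
\[
\W(I)=\bigcap_{p=2,4,6}L^p(I;W_p),\qquad\cN(I)=L^2(I;r^{-1}L^2)+L^{3/2}(I;L^{6/5}).
\]
The maps $U:L^2\to\W$ and $\Gamma:\cN\to\W$ are bounded (see Section \ref{sec:lin}), and $\|Fu\|_\cN\le\|F\|_{L^2_tL^2}\|u\|_{L^6_tL^3}$. Let
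\[
V_0=4r^{-2}\big(1-h_3(r/s(t))\big).
\]

\begin{lem}\label{lem:lin}
Let $s:[0,T]\to(0,\infty)$ be measurable, and let $\|V-V_0\|_{L^2_tL^2}$ be sufficiently small. For each $\phi\in\W([0,T])$, the equation $u=\phi-i\Gamma(Vu)$ has a unique solution in $\W([0,T])$, and $\|u\|_\W\lec\|\phi\|_\W$.

Let $I_0,I_1,\dots$ be consecutive subintervals, starting at $0$, such that
\[
|I_j||I_k|\le2^{3+j-k}\operatorname{dist}(I_j,I_k)^2\qquad(k\ge j+2).
\]
Then
\begin{equation}\label{env}
\|u\|_{\W(I_k)}\lec\sum_{j\le k}2^{-\sigma(k-j)}\|\phi\|_{\W(I_j)} .
\end{equation}
The constants, and $\sigma\in(0,\frac16)$, are independent of $T$ and $s$.
\end{lem}

The proof is in Section \ref{sec:lin}. Dispersive bounds for $q$ with a moving scale were first proved in \cite[Theorem 1.3]{BPT}. The lemma needs no regularity of $s$, and we will use \eqref{env} twice.

By \eqref{V}, \eqref{zY} and Hardy's inequality, for every $\rho\ge s$,
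\begin{equation}\label{Vest}
\|V-V_0\|\lec\|q\|_{L^4}^2+Y(t,\rho)+(s/\rho)^2Y(t).
\end{equation}
So $\|V-V_0\|_{L^2_tL^2}\lec\|q\|_\W+\|q\|_\W^2$. Lemma \ref{lem:lin} and a continuity argument give $\|q\|_{\W(I_{\max})}\lec\de$, hence \eqref{kato}.

For $p=2,4,6$ we have
\begin{equation}\label{disp}
\|U(t)f\|_{W_p}\lec\|f\|^{1-2/p}\|f\|_X^{2/p},\qquad\|U(t)f\|_{W_p}\lec(\rho/|t|)^{2/p}\|f\|,
\end{equation}
the second when $f$ is supported in $r\le\rho$. The first holds because $U(t)$ preserves $X\subset L^\infty$. The second follows from the decay estimates in Section \ref{sec:lin}.

Now assume \eqref{tail}. Then $|q(0,r)|+r|q_r(0,r)|\lec1/r$ for large $r$. We split $q(0)$ into a piece of bounded support and dyadic pieces at $r\sim2^j$, whose $L^2$ norms are $O(1)$ and whose $X$ norms are $O(2^{-j})$. Summing \eqref{disp} gives $\|U(t)q(0)\|_{W_p}\lec t^{-1/p}$ for $t\ge1$. We apply \eqref{env} to $I_k=[t-2^{-k}t,\,t-2^{-k-1}t]$, on which the free wave has norm $O(2^{-k/6})$. The result, with a constant depending on the data, is
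\begin{equation}\label{displocal}
\ep([t-\rho^2,t])\lec(\rho/\sqrt t)^\sigma\qquad(t\ge2,\ \rho\le\sqrt t).
\end{equation}

\section{Parameter evolution}\label{sec:par}

The identities in this section hold in the sense of distributions. Let $\vec w=(aq)\circ\be$ and $g=\vec w\cdot\bff$, so that $|g|\lec|q|$ and $|\vec w\cdot\vec h[\mu]|\lec|z||q|$. The first equation of \eqref{qeq} says
\[
\vec v_t=\vec w_r+(\vec w\cdot\vec v_r)\vec v+\frac{1-2v_3}r\vec w .
\]
Taking the product with $\bff$ and using \eqref{f}, we get
\begin{equation}\label{zeq}
z_t+ih_3^s\dot\al z+(1+\gamma)h_1^s\dot\mu=-L^{s*}g+\cR,\qquad|\cR|\lec|q|^2+|q||z|/r .
\end{equation}
Pair this with $s^{-2}\varphi^s$ and use $(z_t|\varphi^s)=-(z|\p_t\varphi^s)$. The left side gives $\dot\mu+O(\de|\dot\mu|)$, and so
\begin{equation}\label{mudot}
s|\dot\mu|\lec Y(t,s).
\end{equation}
For $Z=e^{i\al}z$, equation \eqref{zeq} becomes
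\begin{equation}\label{Zeq}
Z_t=i(1-h_3^s)\dot\al Z-e^{i\al}\big[(1+\gamma)h_1^s\dot\mu+L^{s*}g-\cR\big].
\end{equation}

We multiply \eqref{Zeq} by the zero mode. Put
\[
\Omega=\frac2\pi r^2h_1=\frac2\pi(1+h_3),\qquad\chi(r)=\frac2\pi\int_r^\infty h_1^2\,r'dr'.
\]
Then $\chi(r)=1+O(r^6)$ and $\chi(r)\lec r^{-2}$. We also have the identities
\[
-\Omega^sL^{s*}g=r\p_r(\Omega^sg/r),\qquad-\Omega^sh_1^s=r\p_r\chi^s,\qquad\p_th_3^s=-(h_1^s)^2\Re\dot\mu .
\]
They give the conservation law
\begin{equation}\label{cons}
\begin{gathered}
\p_t(\Omega^sZ)=r\p_rb+n,\qquad b=e^{i\al}\Big(\frac{\Omega^sg}r+\chi^s\dot\mu\Big),\\
|n|\lec h_1^s|z||\dot\mu|+|q|^2+|q||z|/r .
\end{gathered}
\end{equation}

Fix $0\le\psi\in C_c^\infty((\frac12,1))$ with $\int\psi\,dr/r=1$. For $y\in\R$ and $\rho=e^y$, let $Q(t,y)$, $B(t,y)$, $E(t,y)$ be the integrals of $\Omega^sZ$, $b$, $n$ against $\psi(r/\rho)\,dr/r$. Then
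\begin{equation}\label{flat}
Q_t=B_y+E .
\end{equation}
By \eqref{zY} and \eqref{mudot}, with all norms taken in $dy$ over $(-\infty,y_1)$,
\begin{equation}\label{QB}
\big\||Q|/\rho+\rho|B|+\rho|B_y|\big\|_{L^2\cap L^\infty}+\|E\|_{L^1\cap L^\infty}^{1/2}\lec Y\big(t,\max(e^{y_1},s)\big).
\end{equation}
For $\rho\le s$ we have in addition
\begin{equation}\label{small}
|Q|\lec\de(\rho/s)^4,\qquad|B-e^{i\al}\dot\mu|+|B_y|\lec(\rho/s)^3Y(t)/s .
\end{equation}

\section{Normal form for the parameter dynamics}\label{sec:nf}

For each $t$, define $M(t,y)\in\C$ and $A(t,y)$ by
\begin{equation}\label{M}
M_y=e^{-i\Im M}Q,\qquad M(t,-\infty)=\mu(t),\qquad A(t,y)=\int_{-\infty}^y|Q(t,y')|\,dy'.
\end{equation}
Thus $|M-\mu|\le A$. By \eqref{flat}--\eqref{small}, $Q_t$ is locally integrable in $t$ with values in $L^1(-\infty,y)$. Hence $M$ is absolutely continuous in $t$, and the chain rule holds along Lipschitz curves $y=y(t)$.

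\begin{lem}\label{lem:nf}
We have $M_t=e^{-i\Im M}B+D$, where
\[
|D(t,y)|\lec e^{A(t,y)}\,Y\big(t,\max(e^y,s)\big)^2 .
\]
\end{lem}

\begin{proof}
By \eqref{small}, $D(t,-\infty)=0$. Write $\tilde Q=e^{-i\Im M}Q$ and $\tilde B=e^{-i\Im M}B$. Differentiating \eqref{M} in $t$ and using \eqref{flat}, we find
\[
D_y=e^{-i\Im M}E+i\big(\tilde B\Im\tilde Q-\tilde Q\Im\tilde B\big)-i\tilde Q\Im D .
\]
So $|D_y|\le|E|+2|Q||B|+|Q||D|$. Now apply Gronwall's inequality and \eqref{QB}.
\end{proof}

\begin{lem}\label{lem:osc}
Let $I\subset I_{\max}$ be compact and $\ep=\ep(I)$. Let $\La\ge e$ satisfy $|I|\le e^\La\inf_Is^2$. Then:
\begin{enumerate}
\item $A(t,\log|I|^{1/2})\lec\de+\ep\sqrt\La$ for $t\in I$;
\item $\osc_I\mu\lec1$ if $\ep^2\La\lec1$;
\item $\osc_I\mu\lec\log\La+\ep^2\La/\log\La$ in all cases.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y_1=\log|I|^{1/2}$. For $y\le y_1$, choose an interval $J\subset I$ of length $\rho^2=e^{2y}$ containing $t$. Averaging over $J$ and using \eqref{flat},
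\begin{equation}\label{avg}
|Q(t,y)|\le\|Q/\rho\|_{L^2_t(J)}+\|\rho B_y\|_{L^2_t(J)}+\|E\|_{L^1_t(J)} .
\end{equation}
Enlarge $J$ to $I$ on the right, and integrate over $\log s(t)<y<y_1$. This range has length at most $\La$, so \eqref{QB} gives the bound $\ep\sqrt\La+\ep^2$. The range $y<\log s(t)$ contributes $O(\de)$ by \eqref{small}. This proves (1).

Let $A^*=\sup_IA(\cdot,y_1)$. By \eqref{QB}, $\int_I|B(t,y_1)|dt\lec\ep$. Integrating Lemma \ref{lem:nf} at $y=y_1$, we get
\begin{equation}\label{oscA}
\osc_I\mu\lec A^*+\ep+e^{A^*}\ep^2 ,
\end{equation}
which gives (2). For (3), let $\ep_0=c\La^{-1/2}\log\La$, and cut $I$ into at most $1+\ep^2/\ep_0^2$ intervals $I'$ with $\ep(I')\le\ep_0$. If $c$ and $\de$ are small, then $A^*\le1+\frac12\log\La$ on each of them. So each contributes $O(\log\La)$ by \eqref{oscA}.
\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{thm1}.}
By scaling, let $s(0)=1$. For $t\in I_{\max}$ put $\La=\log(e^e+t/\inf_{[0,t]}s^2)$. By Lemma \ref{lem:osc}(3) and \eqref{kato},
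\[
\La\le\log t_*+\osc_{[0,t]}\mu\le\log t_*+C\log\La+C\de^2\La/\log\La .
\]
Hence $\La\lec\log t_*$. This proves \eqref{unif}, and therefore global existence. Applying Lemma \ref{lem:osc}(3) on $[t_0,t]$ gives
\[
\limsup_{t\to\infty}\frac{|\mu(t)|\log\log t}{\log t}\lec\ep([t_0,\infty))^2 .
\]
Letting $t_0\to\infty$ proves the second line of \eqref{rates}. The first line is proved in the next section.

If $a_1>0$, then \eqref{conv} follows from $\|q(t)\|\to0$. For $a_1=0$ we must show $\|z(t)\|_{L^\infty}\to0$. For $\psi_0\in C_c^\infty((0,\infty))$, let $Z_0(t,\rho)=\int Z\psi_0(r/\rho)\,dr/r$. By \eqref{zY}, \eqref{mudot} and \eqref{Zeq},
\[
|Z_0|\lec\rho Y,\qquad|\p_tZ_0|\lec Y/\rho+Y^2 .
\]
If $\rho^2\le t/2$, averaging as in \eqref{avg} gives $|Z_0(t,\rho)|\lec\ep([t/2,t])$. If $\rho^2>t/2$ and $t>t_0$, then $|Z_0(t,\rho)|\lec|Z_0(t_0,\rho)|+\ep([t_0,\infty))$. Since $Z_0(t_0,\rho)\to0$ as $\rho\to\infty$, we conclude that $\sup_\rho|Z_0(t,\rho)|\to0$. Finally $|Z(r)-Z(r')|\lec\de|\log(r/r')|^{1/2}$, so it suffices to take $\psi_0$ concentrated near $1$. \qed

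\section{Asymptotic formula and prescribed motions}\label{sec:asy}

\subsection{The asymptotic formula}
Assume the hypotheses of Theorem \ref{thm2}(1). If $a_1>0$ we use \eqref{disslocal}. If $a_1=0$ we use \eqref{displocal} and \eqref{avg}. In both cases
\[
|Q(t,y)|\lec\min\big(\|z(t)\|_{L^\infty},(e^y/\sqrt t)^\sigma\big)\qquad(t\ge2,\ e^y\le\sqrt t).
\]
Hence $A(t,\log\sqrt t)\to0$. Setting $\tmu(y)=M(e^{2y},y)$, we obtain $\mu(t)=\tmu(\log\sqrt t)+o(1)$.

In the rest of this section $L^p$ means $L^p((0,\infty),dy)$, and $\rho=e^y$. By Lemma \ref{lem:nf} and \eqref{kato},
\begin{equation}\label{tmu}
\tmu'=e^{-i\Im\tmu}H+L^1,\qquad H(y)=Q(\rho^2,y)+2\rho^2B(\rho^2,y).
\end{equation}
By \eqref{QB}, $|H|\lec\rho Y(\rho^2)$, so $H\in L^2$. Thus $\tmu'\in L^2+L^1$. The Cauchy--Schwarz inequality gives $\tmu(y)=o(\sqrt y)$, which completes the proof of Theorem \ref{thm1}.

To identify $H$, let $G_1(y)=\int_0^{\rho^2}B(t,y)\,dt$. Then $|G_1|\le\|\rho B\|_{L^2_t}$, so $G_1\in L^2$ by \eqref{QB} and \eqref{kato}. By \eqref{flat},
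\[
G_1'=H-Q(0,y)-\int_0^{\rho^2}E\,dt=H-Q(0,y)+L^1 .
\]
Since $\omega=Z+O(h_1^s)$ for $r\ge s$, we have
\[
Q(0,y)=\frac4\pi\int\omega_0(e^{y+x})\psi(e^x)\,dx+O(e^{-2y})=\frac4\pi\omega_0(e^y)+G_2'+L^1 .
\]
Here $G_2\in L^2$ is the convolution of $\omega_0(e^y)$ with a bounded, compactly supported kernel. It exists because $\psi(e^x)\,dx$ minus the Dirac mass has integral zero. With $G=G_1+G_2$ we arrive at
\[
H=\frac4\pi\omega_0(e^y)+G'+L^1,\qquad G\in L^2,\qquad G'\in L^2+L^1 .
\]
In particular $G$ is bounded and tends to $0$. Define
\begin{equation}\label{zeta}
\zeta=\tmu-e^{-i\Im\tmu}G .
\end{equation}
We have $G\tmu'\in L^1$, so \eqref{tmu} gives $\zeta'=\frac4\pi e^{-i\Im\tmu}\omega_0(e^y)+L^1$. We may replace $\Im\tmu$ by $\Im\zeta$, because $G\,\omega_0(e^y)\in L^1$. This proves Theorem \ref{thm2}(1).

\subsection{Prescribing the motion}
Let $\zeta_*'\in L^2$, and let $y_0$ be large. Let $\xi$ be the convolution of $\zeta_*'1_{(y_0,\infty)}$ with a fixed smooth, compactly supported function of integral one. Then $\xi$ and its first two derivatives are small in $L^2\cap L^\infty$, and $\int_0^y\xi=\zeta_*(y)-\zeta_*(y_0)+o(1)$.

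Take a smooth partition of unity $\sum_{k\in\Z}\psi_1(y-k)=1$ with $0\le\psi_1\in C_c^\infty((-1,1))$. For real numbers $\beta=(\beta_k)_{k\ge1}$, define the initial data by \eqref{dec} with $\mu=0$ and
\[
z(e^y)=\frac\pi4\,\xi(y)\sum_{k\ge1}e^{i\beta_k}\psi_1(y-k).
\]
These data lie in $\Sigma(\de)$ and satisfy \eqref{tail}. By dominated convergence they depend continuously on $\beta$ in the product topology.

Each $\Im\tmu(k)$ is therefore a continuous function on the compact torus $(\R/2\pi\Z)^{\mathbb N}$, so it is bounded by some $C_k$. The Schauder--Tychonoff theorem on $\prod_k[-C_k,C_k]$ provides $\beta$ with $\beta_k=\Im\tmu(k)$ for all $k$.

For this choice, \eqref{zeta} gives, when $y\ge1$ and $|y-k|\le1$,
\[
|\beta_k-\Im\zeta(y)|\le|G(y)|+\int_{y-1}^{y+1}|\tmu'| .
\]
The right side is square integrable. Since $\omega_0=z+O(r^{-2})$, formula \eqref{ode} becomes $\zeta'=\xi+L^1$. Hence $\mu(t)=\zeta_*(\log\sqrt t)+\text{const}+o(1)$. A rotation and a scaling of the solution remove the constant, because $\zeta_*(y+y_1)-\zeta_*(y)\to0$ for fixed $y_1$. This completes the proof of Theorem \ref{thm2}. \qed

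\section{Special estimates for Schr\"odinger maps: refocusing waves}\label{sec:sharp}

Let $a=i$. Theorem \ref{thm3} will follow from the next statement.

\begin{prop}\label{prop}
Let $\mu_b\in\C$, $q_b\in C_c^\infty((0,\infty))$ and $\eta>0$ satisfy $\sqrt\pi(\|q_b\|+\eta)<\de_0$. For either sign and all sufficiently large $T$, there are data with $\mu(0)=\mu_b$ and $\|q(0)-q_b\|\le\eta$ such that
\[
\pm\log s(T)\ge c\eta^2\log T/\log\log T .
\]
Here $c>0$ is an absolute constant.
\end{prop}

In the proof, implicit constants may depend on $\mu_b,q_b,\eta$. We write $T=e^{4\La}$ and set
\begin{gather*}
\tau_1=e^\La,\qquad\tau_2=e^{2\La},\qquad\tau_*=\La^{10}\tau_2,\qquad\tau_3=e^{3\La},\\
\ka=\frac{4\pi\log\La}\La,\qquad N=\Big\lfloor\frac{\eta^2}{\ka^2\La}\Big\rfloor .
\end{gather*}
For $1\le j\le N$, let $t_j=j\tau_3$ and $J_j=[t_j-\tau_2,t_j+\tau_2]$.

\subsection{The data}
For $\Re\tau>0$, the function
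\[
\Phi(\tau,r)=\frac{1-e^{-r^2/(4\tau)}}r
\]
solves $\Phi_\tau=\Delta_1\Phi$. Its Hankel transform of order one is $e^{-\tau\xi^2}/\xi$. Define the free waves
\[
\Psi(t)=\Phi(\tau_1+it)-\Phi(\tau_*+it),\qquad q^\flat(t)=\ka\sum_{j=1}^Ne^{i\beta_j}\Psi(t-t_j),
\]
with phases $\beta\in\R^N$ to be chosen. By Plancherel's theorem,
\[
(\Psi(t)|\Psi(0))=\frac12\log\frac{(\tau_1+\tau_*+it)^2}{(2\tau_1+it)(2\tau_*+it)} .
\]
This is $(\frac12+o(1))\La$ at $t=0$, and $O(\tau_*^2/t^2)$ for $|t|\ge\tau_3$. So $\|q^\flat\|\le\eta$. We take the data
\[
\mu(0)=\mu_b,\qquad q(0)=q_b+q^\flat(0).
\]
Since $q(0)\in X$, the solution has $\dot H^2$ regularity. By \eqref{unif}, $s(t)=e^{o(\La)}$ on $[0,T]$. This and all the bounds below are uniform in $\beta$.

Directly from the definition,
\[
|\Psi(t,r)|\lec\min\big(r/\ell(t)^2,1/r\big),\qquad\ell(t)^2=\tau_1+|t|+t^2/\tau_* .
\]
Hence $\|\Psi(t)\|_{W_p}^p\lec\ell(t)^{-2}$ for $p=2,4,6$, and
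\begin{equation}\label{ell}
\int_\R\frac{dt}{\ell^2}\lec\La,\qquad\int_{|t|>\tau_2}\frac{dt}{\ell^2}\lec\log\La,\qquad\int_{|t|>\tau_3/2}\frac{dt}{\ell^2}\lec e^{-c\La}.
\end{equation}
So, up to $O(e^{-c\La})$ in $\W$, the $j$th wave is confined to $|t-t_j|\le\tau_3/2$. Put $I^-=[0,\tau_3/2]$ and $I^+=[\tau_3/2,T]$. Since $N\ka^2\La\lec1$, we get
\begin{equation}\label{qflat}
\begin{gathered}
\|q^\flat\|_{L^4_tL^4}\lec\ka^{1/2},\qquad\|q^\flat\|_{L^6_tL^3}\lec\ka^{2/3},\\
\|q^\flat\|_{\W(I^-)}+\|q^\flat/r\|_{L^2_tL^2(r<e^{\La/4})}\lec e^{-c\La}.
\end{gathered}
\end{equation}

\subsection{Comparison with the free waves}
Let $V$ be the potential \eqref{V} of the solution. Write $q=q^0+q^1$, where
\[
q^0=U(t)q_b-i\Gamma(Vq^0),\qquad q^1=q^\flat-i\Gamma(Vq^1).
\]
We apply \eqref{env} to the intervals $[0,1],[1,2],[2,4],\dots$ and use \eqref{disp}. This gives $\|q^0\|_{\W([t,T])}\lec t^{-\sigma}$ for $t\ge1$. Lemma \ref{lem:lin} also gives
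\[
\|q^1\|_{\W(I^-)}\lec e^{-c\La},\qquad\|q^1-q^\flat\|_{\W([0,T])}\lec\|Vq^\flat\|_{\cN([0,T])} .
\]
Let $d=\|q-q^\flat\|_{\W(I^+)}\lec1$. By \eqref{qflat}, the norms $\|Vq^\flat\|_{\cN(I^-)}$ and $\|V_0q^\flat\|_{\cN(I^+)}$ are $O(e^{-c\La})$. By \eqref{Vest} with $\rho=e^{\La/4}$, we have $\|V-V_0\|_{L^2(I^+;L^2)}\lec\ka+d$. Therefore $d\lec e^{-c\La}+(\ka+d)\ka^{2/3}$, and we conclude that
\begin{equation}\label{d}
d\lec\ka^{5/3},\qquad\|q\|_{L^4(I^+;L^4)}^2\lec\ka .
\end{equation}

Call $j$ \emph{good} if $\|(q-q^\flat)/r\|_{L^2(J_j;L^2)}\le\La^{-2.1}$. By \eqref{d}, at most $d^2\La^{4.2}\le\La^{0.9}$ indices are not good. Lemma \ref{lem:osc}, with $5\La$ in place of $\La$, controls $\mu$ outside the good intervals as follows.
\begin{itemize}
\item On $[0,\La]$, \eqref{unif} gives $\osc\mu\lec\log\La$. On $[\La,\tau_3/2]$ we have $\ep\lec\La^{-\sigma}$, so $\osc\mu\lec\La^{1-2\sigma}$.
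\item On each of the $N+1$ components of $I^+\setminus\bigcup J_j$, \eqref{ell} and \eqref{d} give $\ep^2\lec\ka^2\log\La$. So $\osc\mu\lec1$.
\item On any $J_j$ we have $\ep^2\lec\ka^2\La$. So $\osc\mu\lec\log\La$.
\end{itemize}
Since $N\sim\eta^2\La/(\log\La)^2$, these bounds add up to
\begin{equation}\label{loss}
\text{(total change of $\mu$ outside the good intervals)}=o(N\log\La).
\end{equation}

\subsection{The equation on a good interval}
For each $j$, shift time so that $t_j=0$, and write $J=[-\tau_2,\tau_2]$. Put
\begin{gather*}
\tau=\tau_1+it,\qquad K=\La^{0.55},\qquad\rho(t)=|\tau|^{1/2}/K,\qquad\rho_0=\rho(0),\\
\tmu_j(t)=M(t,\log\rho(t)).
\end{gather*}
Note that $s/\rho_0\le e^{-c\La}$. To compare the frame $\be$ with the fixed frame $\bi$, define
\[
\lambda(t,r)=\tfrac12\,\bar\be\cdot\bi,\qquad\lambda(t)=\int\lambda(t,r)\psi(r/\rho_0)\frac{dr}r,\qquad\lambda_j=\lambda(0).
\]
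We have $|\be\cdot\bi|=1-v_3$, $\lambda(t,\infty)=1$, and
\begin{equation}\label{lam}
\lambda_r=-\tfrac12(\bar\be\cdot\vec v_r)\omega,\qquad\lambda_t=-iS\lambda-\tfrac12(\bar\be\cdot\vec v_t)\omega .
\end{equation}
The first identity gives $|\lambda_j-1|\lec\de_0^2+e^{-c\La}$. So we may assume $|\lambda_j-1|\le\frac1{10}$.

\begin{lem}\label{lem:good}
If $j$ is good, then $|\tmu_j-\mu|\lec1$ on $J$, and
\[
\frac{d\tmu_j}{dt}=\frac{\ka\lambda_je^{i\beta_j}}\pi\,\frac{e^{-i\Im\tmu_j}}{t-i\tau_1}+\err,\qquad\|\err\|_{L^1(J)}\lec\La^{-1.05}=o(\ka).
\]
\end{lem}

\begin{proof}
Put $d_j(t)=\|(q-\ka e^{i\beta_j}\Phi(\tau))/r\|$ and $Y_*(t)=Y(t,\rho(t))$. The omitted term $\ka\Phi(\tau_*+it)$ contributes $O(\ka\La^{-5})$ to $\|d_j\|_{L^2(J)}$, and the other waves contribute $O(e^{-c\La})$. Since $|\Phi|\lec\min(r/|\tau|,1/r)$,
\[
Y\lec\ka|\tau|^{-1/2}+d_j,\qquad Y_*\lec\ka K^{-1}|\tau|^{-1/2}+d_j .
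\]
As $\int_Jdt/|\tau|\lec\La$, we have the following bounds in $L^2(J)$:
\begin{equation}\label{sizes}
\begin{gathered}
\|d_j\|_{L^2(J)}\lec\La^{-2.1},\qquad\|Y\|_{L^2(J)}\lec\La^{-0.5}\log\La,\qquad\|Y_*\|_{L^2(J)}\lec\La^{-1.05}\log\La,\\
\|1/\rho\|_{L^2(J)}\lec\La^{1.05},\qquad\|\rho/\tau\|_{L^2(J)}\lec\La^{-0.05}.
\end{gathered}
\end{equation}
Apply Lemma \ref{lem:osc}(1) to a subinterval of $J$ of length $\rho(t)^2$ containing $t$. There $\ep\lec\ka$, so $A(t,\log\rho(t))\lec1$. This proves the first claim. By Lemma \ref{lem:nf} and \eqref{QB},
\begin{equation}\label{step0}
\frac{d\tmu_j}{dt}=e^{-i\Im\tmu_j}B(t,\log\rho(t))+O\big(Y_*^2+\rho Y_*/|\tau|\big).
\end{equation}

\emph{Step 1: the flux.} For $\rho_0/2\le r\le\rho(t)$, \eqref{zY} and \eqref{lam} give
\[
|\omega|+|\lambda(t,r)-\lambda(t)|\lec\rho Y_*+e^{-c\La}.
\]
In this range $e^{i\al}\bff=\bi+O(h_1^s)$, and $\vec w\cdot\bi=iq\lambda(t,r)+O(|\omega|^2|q|)$. We insert this in the definition of $b$, and bound $\chi^s\dot\mu$ by \eqref{mudot}. The result is
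\[
B(t,\log\rho)=\frac{4i}\pi\lambda(t)\int\frac qr\,\psi(r/\rho)\frac{dr}r+O\big(Y_*^2+e^{-c\La}Y_*/\rho\big).
\]
Since $\Phi/r=(1+O(K^{-2}))/(4\tau)$ for $r\le\rho$, and $i/\tau=1/(t-i\tau_1)$,
\begin{equation}\label{step1}
B(t,\log\rho)=\frac{\ka\lambda(t)e^{i\beta_j}}{\pi(t-i\tau_1)}+O\Big(\frac\ka{K^2|\tau|}+\frac{d_j}\rho+Y_*^2+\frac{e^{-c\La}Y_*}\rho\Big).
\end{equation}
By \eqref{sizes}, all the errors in \eqref{step0} and \eqref{step1} are $O(\La^{-1.05})$ in $L^1(J)$. To replace $\lambda(t)$ by $\lambda_j$, it suffices to prove
\begin{equation}\label{lamvar}
\int_J|\dot\lambda|\,dt\lec\La^{-3/2}(\log\La)^2 .
\end{equation}

\emph{Step 2: the rotation of the frame.} We use \eqref{lam} and \eqref{V}, and integrate by parts in the term containing $\be\cdot\vec v_t=-iL^*q$. This gives
\begin{equation}\label{step2}
|\dot\lambda|\lec\Big|\int_{\rho_0}^\infty\Theta\,\frac{dr}r\Big|+Y_*^2+s^2\rho_0^{-3}Y .
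\end{equation}
Let $\cJ f=r^{-2}\int_0^rfr'^2dr'$, so that $f\mapsto\cJ f/r$ is bounded on $L^2(dr/r)$. The equation for $\nu_r$ gives
\[
\p_r\big(r^2(\nu+\cJ q)\big)=r^2(1-v_3)(q+2\nu/r).
\]
Integrate from $\rho_0$, using $1-v_3\le|\omega|^2$ for $r\ge\rho_0$ and $\|z/r\|_{L^4}\lec\|q\|_{L^4}$. We obtain
\[
\|(\nu+\cJ q)/r\|_{L^2((\rho_0,\infty),dr/r)}\lec Y_*+\|q\|_{L^4}^2+e^{-c\La}Y+s^2\rho_0^{-3}.
\]
Introduce the bounded quadratic form on $L^2(dr/r)$
\[
\cQ(f)=\int_0^\infty\Big(\frac12|f|^2-\frac2r\Re(\bar f\cJ f)\Big)\frac{dr}r .
\]
The previous bound shows that
\[
\int_{\rho_0}^\infty\Theta\,\frac{dr}r=\ka^2\cQ(\Phi(\tau))+O\Big(d_j^2+Y\big(d_j+Y_*+\|q\|_{L^4}^2+e^{-c\La}Y+s^2\rho_0^{-3}\big)\Big).
\]
We have $\|s^2\rho_0^{-3}\|_{L^2(J)}\le e^{-\La/2+o(\La)}$. So by \eqref{d} and \eqref{sizes}, the errors here and in \eqref{step2} are $O(\La^{-3/2}(\log\La)^2)$ in $L^1(J)$.

\emph{Step 3: a cancellation.} With $x=r^2/(4\tau)$ we have $\cJ\Phi=\frac12\big(1-(1-e^{-x})/x\big)$. Hence
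\[
r^2\Big(\frac12|\Phi|^2-\frac2r\Re(\bar\Phi\cJ\Phi)\Big)=|1-e^{-x}|^2\Re\frac1x-\frac12\big(1-e^{-2\Re x}\big).
\]
This vanishes identically for $\tau=\pm i$. For $|\tau|=|\tau'|=1$ in the closed right half plane, $|\Phi(\tau)-\Phi(\tau')|\lec\min(r|\tau-\tau'|,1/r)$. So $\tau\mapsto\Phi(\tau)$ is $\frac12$-H\"older continuous from this half circle to $L^2(dr/r)$. By scaling,
\[
|\cQ(\Phi(\tau))|=|\tau|^{-1}\big|\cQ(\Phi(\tau/|\tau|))\big|\lec\tau_1^{1/2}|\tau|^{-3/2}.
\]
Thus $\ka^2\cQ(\Phi(\tau))$ is $O(\ka^2)$ in $L^1(J)$, and \eqref{lamvar} follows.
\end{proof}

\subsection{The gain on a good interval}
Let $\ka_j=|\lambda_j|\ka/\pi\ge3.6\,\La^{-1}\log\La$, and put
\[
x=\Re\tmu_j,\qquad\vt=\pi+\beta_j+\arg\lambda_j-\Im\tmu_j,\qquad F_1+iF_2=\ka_j\frac{t+i\tau_1}{t^2+\tau_1^2}.
\]
Lemma \ref{lem:good} becomes
\begin{equation}\label{sys}
\begin{aligned}
\dot\vt&=F_1\sin\vt+F_2\cos\vt+\err_1,\\
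\dot x&=-F_1\cos\vt+F_2\sin\vt+\err_2,
\end{aligned}
\end{equation}
with errors $o(\ka)$ in $L^1(J)$. Here $F_1$ is odd, $\int_0^{\tau_2}F_1=\ka_j\La+o(1)$, $F_2>0$, and $\int F_2\le\pi\ka_j$.

\begin{lem}\label{lem:gain}
Let $j$ be good. If $\vt(\mp\tau_2)=0$, then $\pm\big(x(\tau_2)-x(-\tau_2)\big)\ge5\log\La$.
\end{lem}

\begin{proof}
The form of \eqref{sys} is preserved by $(\vt(t),x(t))\mapsto(-\vt(-t),x(-t))$. So we may assume $\vt(-\tau_2)=0$.

For $t\le0$ we have $F_1\le0$. As long as $|\vt|\le\pi$, this gives $\frac d{dt}|\vt|\le F_2+|\err_1|$. Hence $|\vt|\lec\ka$ for $t\le0$, and
\[
x(0)-x(-\tau_2)\ge\ka_j\La-o(1).
\]
Let $F_0=F_1\vt^{-1}\sin\vt\le0$, and note that $\int_{-\tau_1}^0|F_0|\le\ka_j$. Then
\[
\vt(0)=\int_{-\tau_2}^0e^{\int_t^0F_0}(F_2\cos\vt+\err_1)\,dt\ge\frac12\int_{-\tau_1}^0F_2\,dt-o(\ka)\ge c\ka .
\]

For $t\ge0$ we have $F_1\ge0$. So $\dot\vt\ge-|\err_1|$ when $0<\vt<\pi/2$, and $\dot\vt\le|\err_1|$ when $\pi<\vt<3\pi/2$. It follows that $c\ka/2\le\vt\le\pi+o(1)$ for $t\ge0$. By \eqref{sys},
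\[
\frac d{dt}\Big(x+2\log\sin\frac\vt2\Big)=F_1+O\Big(\frac{F_2+|\err_1|+|\err_2|}\ka\Big).
\]
Thus $x(\tau_2)-x(0)\ge\ka_j\La-2\log\La-O(1)$. The total gain is at least $5.2\log\La-O(1)$.
\end{proof}

\medskip\noindent{\bf Proof of Proposition \ref{prop}.}
Consider the map
\[
\R^N\ni\beta\mapsto\big(\Im\tmu_j(\mp\tau_2)-\arg\lambda_j-\pi\big)_{1\le j\le N}\in\R^N .
\]
It is continuous by continuous dependence on the data. It is $2\pi$-periodic in each variable, because $\mu(0)$ is fixed. Hence it is bounded, and Brouwer's theorem gives a fixed point. For this $\beta$, the hypothesis of Lemma \ref{lem:gain} holds on every good interval. Lemmas \ref{lem:good} and \ref{lem:gain}, together with \eqref{loss}, give
\[
\pm\Re\big(\mu(T)-\mu(0)\big)\ge(5-o(1))N\log\La .
\]
This proves the proposition, since $N\log\La\ge c\eta^2\log T/\log\log T$. \qed

\medskip\noindent{\bf Completion of the proof of Theorem \ref{thm3}.}
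For (1), take $\mu_b=0$, $q_b=0$ and $\eta=\de/2$. For (2), note that $\Sigma(\de)$ is a Baire space, by the coordinates $(\mu,q)$. Let $O_n^\pm$ be the set of data such that
\[
\pm\log s(t)>n\varpi(t)\log t/\log\log t\quad\text{for some }t>n .
\]
It is open by continuous dependence. It is dense by Proposition \ref{prop}, because $q_b$ ranges over a dense set, $\eta$ is arbitrarily small, and $\varpi(T)\to0$. The intersection of all the $O_n^\pm$, $n\ge3$, is the required set. \qed

\section{Proofs of the key linear estimates}\label{sec:lin}

\subsection{The free evolution}
If $u=U(t)f$, then $e^{i\theta}u$ is a free Schr\"odinger wave on $\R^2$, and $u/r$ is a radial one on $\R^4$. So we have the Strichartz estimates in $L^p_tL^{\tilde p}$, where $1/p+1/\tilde p=1/2$ and $p>2$ (see \cite{KT}). We also have the homogeneous and retarded smoothing estimates in $L^2_t(rL^2)$ \cite{KY}. The mixed retarded estimates follow from the Christ--Kiselev lemma \cite{CK}, since the time exponents differ. Thus $U:L^2\to\W$ and $\Gamma:\cN\to\W\cap C_tL^2$ are bounded.

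Write $\mathsf J$ for the Bessel function of order one. The Hankel transform, Plancherel's theorem in $t$, and $\int\mathsf J^2dr/r=\frac12$ give the exact smoothing identity (compare \cite{Si})
\begin{equation}\label{exact}
\int_\R U(-t)\,r^{-2}U(t)f\,dt=\frac\pi2f .
\end{equation}
The kernel of $U(t)$ has modulus $|\mathsf J(rr'/2t)|/(2|t|)$, and $\mathsf J\in L^\infty\cap L^1(dr/r)$. Therefore
\begin{equation}\label{decay}
\|U(t)\|_{L^1+r^{-1}L^2\to L^\infty\cap rL^2}\lec|t|^{-1}.
\end{equation}
This implies the second bound in \eqref{disp}.

\subsection{Smoothing with a moving repulsive potential}
We use the virial multiplier, as \cite{BPST} does for static potentials. We first remove the outgoing wave, so that no boundary terms appear.

\begin{lem}\label{lem:vir}
Let $rF\in L^2(\R;L^2)$ and $\int_\R U(-t)F\,dt=0$. Then $u=\int_{-\infty}^tU(t-t')F\,dt'$ belongs to $L^2(\R;X)$, and
\begin{equation}\label{vir}
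\int_\R\big(\|u_r\|^2+\|u/r\|^2\big)dt=\Im\int_\R(F|ru_r+u)\,dt .
\end{equation}
\end{lem}

\begin{proof}
Let $\hat F(\tau,\xi)$ be the Fourier transform in $t$ and the Hankel transform in $r$. Then $\|rF\|_{L^2_tL^2}\sim\|\hat F\|_{L^2_\tau X_\xi}$, and the hypothesis says that $\hat F(-\xi^2,\xi)=0$ almost everywhere. We claim that
\[
\Big\|\frac{\xi\hat F}{\tau+\xi^2}\Big\|_{L^2(\xi d\xi)}\lec\|\hat F(\tau,\cdot)\|_X .
\]
Where $\xi^2$ is comparable to $-\tau$, this is Hardy's inequality at the point $\xi=\sqrt{-\tau}$. Elsewhere $\xi/|\tau+\xi^2|\lec1/\xi$. Now insert a factor $e^{-\epsilon(t-t')}$ in the definition of $u$. The claim bounds the resulting function in $L^2_tX$ uniformly in $\epsilon>0$. Letting $\epsilon\to0$ gives $u\in L^2_tX$.

For $u\in C_c^\infty(\R\times(0,\infty))$ and $F=u_t-i\Delta_1u$, the identity \eqref{vir} is an integration by parts. Indeed $\int\Im(u_t|ru_r+u)\,dt=0$, and $\Re(-\Delta_1u|ru_r+u)=\|u_r\|^2+\|u/r\|^2$. Such $u$ are dense for the norm $\|u\|_{L^2_tX}+\|rF\|_{L^2_tL^2}$. To see this, first cut off dyadically near $r=0$ and $r=\infty$. The commutators are $O(|u_r|/r+|u|/r^2)$ on the transition regions, so they tend to zero in $L^2_t(r^{-1}L^2)$. Then mollify in $t$, cut off in $t$, and mollify in $r$.
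\end{proof}

\medskip\noindent{\bf Proof of Lemma \ref{lem:lin}.}
Write $|\!|\!|\cdot|\!|\!|$ for the norm of $L^2_tL^2$. First let $V=V_0$, and let $u\in\W$ be a solution. Put $u^1=u-\phi$ and $F=-iV_0\phi$. Extend $V_0$ and $F$ by zero outside $[0,T]$. Extend $u^1$ by zero for $t<0$, and as a free wave $U(t)f_+$ for $t>T$. Then $u^1_t=i(\Delta_1-V_0)u^1+F$. Since $V_0$ is real,
\[
\|f_+\|^2=2\Re\int(F|u^1)\,dt\le2\,|\!|\!|rF|\!|\!|\;|\!|\!|u^1/r|\!|\!| .
\]
Define
\[
G=\frac2\pi r^{-2}U(t)f_+,\qquad u^2=\int_{-\infty}^tU(t-t')G\,dt',\qquad u^3=u^1-u^2 .
\]
Then $|\!|\!|rG|\!|\!|+|\!|\!|u^2/r|\!|\!|\lec\|f_+\|$. By \eqref{exact}, Lemma \ref{lem:vir} applies to $u^3$, with source
\[
-iV_0u^3+(F-G-iV_0u^2).
\]
The first term has the good sign in \eqref{vir}, because $V_0$ is nonincreasing in $r$:
\[
\Im(-iV_0u^3|ru^3_r+u^3)=\tfrac12\big((r\p_rV_0)u^3|u^3\big)\le0 .
\]
Since $0\le r^2V_0\le8$, we get $\|u^3\|_{L^2_tX}\lec|\!|\!|rF|\!|\!|+\|f_+\|$. Combining these bounds gives $|\!|\!|u^1/r|\!|\!|\lec|\!|\!|rF|\!|\!|\lec\|\phi\|_\W$. The boundedness of $\Gamma$ then gives $\|u\|_\W\lec\|\phi\|_\W$.

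The same estimate holds uniformly for $\theta V_0$, $0\le\theta\le1$. By the method of continuity, $1+i\Gamma V_0$ is invertible on $\W$. So is its small perturbation $1+i\Gamma V$.

It remains to prove \eqref{env}. We interpolate off the diagonal, as in \cite{KT}. For $k\ge j+2$, \eqref{decay} bounds the operator
\[
1_{I_k}\Gamma1_{I_j}:L^2_t(L^1+r^{-1}L^2)\to L^2_t(L^\infty\cap rL^2)
\]
by $C2^{-(k-j)/2}$. This operator is also uniformly bounded from $L^{4/3}_tL^{4/3}$ or $L^2_t(r^{-1}L^2)$ into each of $L^8_tL^{8/3}$, $L^\infty_tL^2$ and $L^2_t(rL^2)$. Complex interpolation, with weight $\frac13$ on the first bound, gives
\[
\|1_{I_k}\Gamma1_{I_j}\|_{\cN\to\W}\lec2^{-(k-j)/6}.
\]
This is trivially true for $k=j+1$ as well.

Fix $k$, restrict to $I_0\cup\dots\cup I_k$, and let $w=2^{\sigma j}$ on $I_j$. The time exponents of $\cN$ are at most $2$, and those of $\W$ are at least $2$. So we can sum the blocks in $\ell^2$, and obtain
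\[
\|w\Gamma w^{-1}-\Gamma\|_{\cN\to\W}\lec\sum_{n\ge1}(2^{\sigma n}-1)2^{-n/6}\lec\sigma .
\]
Finally,
\[
(1+i\Gamma V)(wu)=w\phi-i(w\Gamma w^{-1}-\Gamma)(Vwu),
\]
and $V:\W\to\cN$ is bounded. For small $\sigma$ the last term can be absorbed. Hence $\|wu\|_\W\lec\|w\phi\|_\W$, which gives \eqref{env}. \qed

\begin{thebibliography}{99}

\bibitem{BPT} I.~Bejenaru, M.~Pillai and D.~Tataru, \emph{Near soliton evolution for $2$-equivariant Schr\"odinger maps in two space dimensions}, arXiv:2408.16973.

\bibitem{BPST} N.~Burq, F.~Planchon, J.~Stalker and A.~S.~Tahvildar-Zadeh, \emph{Strichartz estimates for the wave and Schr\"odinger equations with potentials of critical decay}, Indiana Univ. Math. J. 53 (2004).

\bibitem{CDY} K.-C.~Chang, W.-Y.~Ding and R.~Ye, \emph{Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. 36 (1992).

\bibitem{CSU} N.-H.~Chang, J.~Shatah and K.~Uhlenbeck, \emph{Schr\"odinger maps}, Comm. Pure Appl. Math. 53 (2000).

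\bibitem{CK} M.~Christ and A.~Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

\bibitem{GKT} S.~Gustafson, K.~Kang and T.-P.~Tsai, \emph{Asymptotic stability of harmonic maps under the Schr\"odinger flow}, Duke Math. J. 145 (2008); arXiv:math/0609591.

\bibitem{GNT} S.~Gustafson, K.~Nakanishi and T.-P.~Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau-Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010); arXiv:0904.0461.

\bibitem{JK} U.~Jeong and T.~Kim, \emph{Classification for the $2$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension $6$}, arXiv:2609.27683.

\bibitem{KY} T.~Kato and K.~Yajima, \emph{Some examples of smooth operators and the associated smoothing effect}, Rev. Math. Phys. 1 (1989).

\bibitem{KT} M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

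\bibitem{MRR} F.~Merle, P.~Rapha\"el and I.~Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013).

\bibitem{Pe} G.~Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. 330 (2014).

\bibitem{Si} B.~Simon, \emph{Best constants in some operator smoothness estimates}, J. Funct. Anal. 107 (1992).

\bibitem{Yin} Y.~Yin, \emph{Construction of infinite time bubble tower solutions for energy critical equivariant Schr\"odinger maps}, arXiv:2610.05075.

\end{thebibliography}
\end{document}
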